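\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\def\mv{{\mathfrak M_v}}
\def\mw{{\mathfrak M_w}}
\def\tv{{\Theta_v}}
\def\tw{{\Theta_w}}
\def\cO{\mathcal O}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cS{\mathcal S}
\def\cX{\mathcal X}
\def\RG{\mathbf R\Gamma}
\def\RHom{\mathbf R\mathrm{Hom}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Stab}{Stab}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\begin{document}
\baselineskip=16pt

\title[On strange duality and vanishing]{On strange duality and vanishing
for $K3$ surfaces in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

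\begin{abstract}
We prove strange duality for primitive orthogonal Mukai vectors of positive
square on every $K3$ surface, in every characteristic, for stability
conditions adapted to the two vectors. The proof also covers the $K3$
categories of cubic and Gushel-Mukai fourfolds. It inverts the duality map by
a residue formula, and yields Kawamata-Viehweg vanishing for determinant line
bundles on smooth moduli spaces of sheaves over $K3$s in all characteristics.
\end{abstract}
\maketitle

\stepcounter{section}
\subsection{Introduction}
Let $X$ be a $K3$ surface over an algebraically closed field $k$. Take two
Mukai vectors $v,w$ with
\begin{equation}\label{vw}
\langle v,w\rangle=0,\qquad v^2=2n-2>0,\qquad w^2=2m-2>0,
\end{equation}
the pairing being $-\chi$. Fix a Bridgeland stability condition for which the
phase of $w$ exceeds that of $v$ by less than $1$, and let $\mv,\mw$ be the
moduli spaces of semistable objects. For an imprimitive vector we mean the
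moduli stack. We write
$$\delta(E,F)=\det\RHom(E,F).$$
Letting one argument of $\delta^{-1}$ vary at a time gives the line bundles
$\tw\to\mv$ and $\tv\to\mw$.

For $E\in\mv$ and $F\in\mw$, the complex $\RHom(E,F)$ has rank zero and lives
in degrees $0$ and $1$. Its determinant is thus a section $\theta$ of
$\tw\boxtimes\tv$, vanishing where $\Hom(E,F)\neq0$. We view it as a map
$$\mathsf D:H^0(\mv,\tw)^\vee\to H^0(\mw,\tv).$$
Le Potier's strange duality problem \cite{LP} is to show that $\mathsf D$ is
bijective. Dualizing $E$ recovers the usual formulation in terms of
$\mathbb H^0(E\otimes^{\mathbf L}F)$.

Over $\mathbb C$, O'Grady studied vectors of square two \cite{OG}. Marian and
Oprea proved the duality for Hilbert schemes \cite{MO2}, for many vectors on
generic $K3$s \cite{MO3}, and along a divisor of elliptic $K3$s \cite{MO4}.
Makarova extended their method \cite{Mak}, and Bayer and Macr\`i treated
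isotropic vectors \cite{BM2}. In characteristic $p$, even the dimensions of
the two sides are in question, for lack of Kodaira vanishing. The theorem of
Deligne and Illusie \cite{DI} needs $p\geq2n$, while the Frobenius splitting of
Hilbert schemes \cite{KT} needs $X$ to be ordinary.

Theorem \ref{main} in Section $4$ shows that, for any $k$ and any $X$,
$$H^{>0}(\mv,\tw)=0,\qquad h^0(\mv,\tw)=\binom{n+m}{n},\qquad
\mathsf D\text{ is an isomorphism.}$$
Here $v,w$ are any primitive vectors satisfying \eqref{vw}, and the stability
condition is generic and {\it adapted} to them. Section $2$ defines adapted
conditions and shows that they always exist, for one of the two signs of $w$.
When $w$ is imprimitive we obtain the vanishing, the dimension formula and the
injectivity of $\mathsf D$. The theorem holds equally for the Kuznetsov
components of complex cubic and Gushel-Mukai fourfolds, where in general there
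is no surface.

In Section $5$ we deduce Theorem \ref{kv}: in every characteristic, a big and
nef determinant line bundle on a smooth Gieseker moduli space has no higher
cohomology. We also draw the consequences for the Verlinde sheaves of
\cite{MO4}.

The main tool is the residue formula of Section $3$, applied to the composition
of maps $E_0\to E\to V$ with $V$ of class $v+w$. It expresses the value of a
section at $E_0$ as an integral of theta functions over a derived Quot scheme
of $V$. Counts of subsheaves were used to prove strange duality on curves in
\cite{Be}, \cite{MO1}, and were taken up for del Pezzo surfaces in \cite{BGJ}.
The residue takes the place of such a count. Describing the diagonal through
$\RHom(E_0,E)$ goes back to Mukai and Markman \cite{Mar}. We also rely on the
reduced derived structures of \cite{STV} and on Halpern-Leistner's form of
Teleman's quantization theorem \cite{HL2}.

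\stepcounter{section}
\subsection{Adapted stability conditions}
From now on $\mathcal D$ is either $\mathbf D^b(X)$, or the Kuznetsov component
of a smooth complex cubic or Gushel-Mukai fourfold. Stability conditions
$\sigma=(Z,\mathcal P)$ lie in the distinguished component $\Stab^\dagger$.

We call $\sigma$ {\it generic} for $v$ if the stable factors of semistable
objects of class $v$ have classes in $\mathbb Qv$. This holds if no
$x\notin\mathbb Qv$ satisfies $x^2\geq-2$ and $Z(x)/Z(v)\in(0,1)$, which is an
open dense condition on $Z$. We use only the following standard facts about
$\mathcal D$.
\begin{itemize}
\item[(A)] The Serre functor is $[2]$, the Mukai lattice is even of signature
$(2,\star)$, and $HH_{-1}(\mathcal D)=0$, $HH_{-2}(\mathcal D)=k$.
\item[(B)] $\Stab^\dagger$ is a covering space of the set of central charges
whose real and imaginary parts span a positive plane, of a fixed orientation,
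orthogonal to no $(-2)$-class. Objects of a given class whose
Harder-Narasimhan phases lie in an interval of length less than $1$ form an
open substack of finite type. Every class of positive square contains a
semistable object.
\item[(C)] If $v$ is primitive and $\sigma$ is generic, then $\mv$ is a smooth
proper connected algebraic space of dimension $2n$ with trivial canonical
bundle. The bundle $\Theta_x$ depends only on the numerical class
$x\in v^\perp$, and $\chi(\Theta_x)=\binom{x^2/2+n+1}{n}$.
\end{itemize}
Over $\mathbb C$, see \cite{Br}, \cite{BM1}, \cite{EGL} for surfaces, and
\cite{BLMS}, \cite{fam}, \cite{PPZ} for fourfolds.

In characteristic $p$, the arguments of \cite{Br} describing $\Stab^\dagger$
are unchanged, and the statements about moduli follow by lifting. We recall the
procedure, since it is needed again in Section $5$. A sublattice
$N\subset\text{Pic}\,X$ of rank at most $10$ containing an ample class lifts
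together with $X$ to a discrete valuation ring $R$ of characteristic zero; see
Proposition A.1 of \cite{LO}, and \cite{Bra}. The tilt conditions
$\sigma_{\omega,\beta}$ with $\omega,\beta\in N_{\mathbb Q}$ extend over $R$.
So do their deformations along paths of central charges in
$(\mathbb Z\oplus N\oplus\mathbb Z)_{\mathbb C}$, by Theorems 1.2 and 1.3 of
\cite{fam}. The relative moduli stacks have finite type and satisfy semistable
reduction. For $v$ primitive and $\sigma$ generic, the relative moduli space is
proper by Theorem 21.24 of \cite{fam}, and smooth by Mukai's trace argument.
Up to autoequivalences and the action of $\widetilde{GL}_2^+(\mathbb R)$, every
$\sigma$ is a limit of tilt conditions, so nonemptiness and the invariants in
(C) specialize from characteristic zero. Finally, a numerically trivial class
in $K(X)$ is a zero-cycle of degree zero. It has trivial determinant line
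bundle because $X$ has trivial Albanese variety.

\vskip.1in

We say that $\sigma$ is {\it adapted} to $(v,w)$ if, after acting by
$\widetilde{GL}_2^+(\mathbb R)$, we have $Z(v)=1$, $Z(w)=\sqrt{-1}$, and
\begin{equation}\label{adapted}
\langle x,\,v+w-x\rangle>0\quad\text{whenever }Z(x)\text{ lies in the open
square }(0,1)^2.
\end{equation}
We always use this normalization. Objects of $\mv$ then have phase $0$, and
objects of $\mw$ have phase $\frac12$.

\begin{lemma}\label{l1}
Let $v,w$ satisfy \eqref{vw}.
\begin{enumerate}
\item[(i)] Every $\sigma$ whose central charge is close enough to
$$Z_0=\frac{\langle v,\cdot\rangle}{v^2}
+\sqrt{-1}\,\frac{\langle w,\cdot\rangle}{w^2}$$
is adapted. Hence, possibly after changing the sign of $w$, there are adapted
conditions generic for both vectors.
\item[(ii)] If $\sigma$ is adapted to $(v,w)$, it is adapted to $(w,-v)$.
\item[(iii)] If $\sigma$ is generic for $w$, the stack of semistable objects of
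class $w$ has dimension at most $w^2+1$. Its strictly semistable locus has
dimension at most $w^2$.
\end{enumerate}
\end{lemma}

\proof Write $x=av+bw+y$ with $y$ orthogonal to $v$ and $w$, and set
$|y|^2=-y^2$. Then
$$\langle x,v+w-x\rangle=a(1-a)v^2+b(1-b)w^2+|y|^2.$$
Suppose $Z(x)$ is in the open square. The expression is clearly positive if
$y=0$. Otherwise $|y|$ is bounded below, since $y$ lies in a fixed lattice. We
have $|Z(y)|\leq\kappa|y|$ with $\kappa$ small, so $a$ and $b$ are within
$\kappa|y|$ of $[0,1]$. The expression is therefore at least
$$|y|^2-(v^2+w^2)(\kappa|y|+\kappa^2|y|^2)>0.$$
This proves (i). The substitution $x\mapsto x+v$ proves (ii).

Part (iii) is Yoshioka's estimate \cite{Y}. The tangent space gives the bound
on the stable locus. A strictly semistable object is an extension of a
semistable $F_2$ by a stable $F_1$. Their classes $w_2,w_1$ are positive
multiples of a primitive vector $w_0$, and we argue by induction on the
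multiple. Over $(F_1,F_2)$, the stack of extensions has dimension
$\langle w_1,w_2\rangle+\hom(F_1,F_2)$. The locus where $\hom(F_1,F_2)=0$
contributes at most
$$(w_1^2+1)+(w_2^2+1)+\langle w_1,w_2\rangle\leq w^2.$$
Elsewhere $F_1$ is one of the finitely many stable factors of $F_2$, and
$\hom(F_1,F_2)\leq\langle w_1,w_2\rangle$. The contribution is at most
$-1+(w_2^2+1)+2\langle w_1,w_2\rangle\leq w^2$. \qed

\stepcounter{section}
\subsection{A residue formula}
Derived stacks are modeled on simplicial commutative rings. All functors,
including symmetric powers, are derived. Degrees are cohomological, and
amplitude means Tor-amplitude.

Fix $r\geq1$. Let $A$ be a perfect complex of rank $-r$ and amplitude $[0,2]$
over a derived stack $S$. Put
$$\Tot A=\Spec\Sym A^\vee,\qquad
\pi:\mathbb P(A)=(\Tot A\setminus0)/\mathbb G_m\to S.$$
Points of $\mathbb P(A)$ are lines in $H^0$ of the fibers of $A$. The degree
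$r$ part of the local cohomology triangle of the zero section reads
\begin{equation}\label{tri}
\cH(A)\to\Sym^rA^\vee\to\pi_\star\cO(r)\to\cH(A)[1].
\end{equation}
It commutes with base change. For two-term complexes this is the
Eagon-Northcott triangle, cf. \cite{J}. We need the three-term case.

\begin{lemma}\label{l2}
There is a morphism $\tau_A:\cH(A)\to\det A\,[r]$, compatible with base change,
with the following properties. Write
$$\gamma_A:\pi_\star\cO(r)\to\det A\,[r+1]$$
for its composition with the boundary map of \eqref{tri}.
\begin{enumerate}
\item[(i)] If $A$ has amplitude $[0,1]$, then $\tau_A$ is an isomorphism.
\item[(ii)] Let $C$ have rank $-r$ and amplitude $[0,1]$, and let $f:A\to C$ be
injective on $H^0$ at every point. The cone of $f$ has rank zero and amplitude
$[0,1]$, so it defines a section $\theta(f)$ of $\det A\otimes\det C^{-1}$. The
pullback $f^\star:\cH(C)\to\cH(A)$ satisfies
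$$\tau_A\circ f^\star=\pm\,\theta(f)\,\tau_C.$$
\item[(iii)] Assume that $S$ is quasi-smooth, and that at every point
$h^0(A)\leq1$ and the natural map $H^1(T_S)\to\Hom(H^0(A),H^2(A))$ is onto.
Then $\gamma_A$ is adjoint to an isomorphism $\cO(r)\cong\pi^!\det A\,[r+1]$.
\end{enumerate}
\end{lemma}

\proof We construct $\tau_A$ over the stack of all such complexes. This stack
has smooth charts $Q$ given by the derived schemes of complexes
$$A^0\stackrel{d_0}\longrightarrow A^1\stackrel{d_1}\longrightarrow A^2,
\qquad d_1d_0=0,$$
with free terms of ranks $a$, $a+c+r$, $c$. The locus where $d_0$ has a
$t$-dimensional kernel has dimension $t(t+r)$ less than the expected dimension
of $Q$. The same holds for the cokernel of $d_1$. Thus $Q$ is a classical
complete intersection, and away from codimension $r+1\geq2$ we have
$A=\mathcal A[-1]$ for a vector bundle $\mathcal A$ of rank $r$. On this open
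set
\begin{equation}\label{can}
\cH(A)=\Sym^r(\mathcal A^\vee[1])=\Lambda^r\mathcal A^\vee[r]=\det A\,[r].
\end{equation}

Over all of $Q$, the complex $\cH(A)$ has an exhaustive filtration with graded
pieces
$$\det A^0\otimes D^l(A^0)\otimes\Lambda^j(A^{1\vee})\otimes D^i(A^{2\vee})\,
[j+2i-a],\qquad i+j=r+a+l,$$
where $D$ denotes divided powers. These lie in degrees $-r-l-i\leq-r$. A
morphism $\cH(A)\to\det A\,[r]$ is therefore the same as a map of sheaves
$H^{-r}(\cH(A))\to\det A$, and there are no higher homotopies. Since $Q$ is
Cohen-Macaulay, \eqref{can} extends uniquely across codimension two. By
uniqueness the extensions descend to the stack. This defines $\tau_A$.

If $c=0$, only the piece with $l=0$ survives. Then $\tau_A$ is a map of shifted
line bundles which is invertible in codimension one, and (i) follows.

For (ii), the hypothesis says that the preimage of the zero section of $\Tot C$
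is set-theoretically the zero section of $\Tot A$. So $f^\star$ is defined. We
again pass to the universal case. Giving $f$ amounts to giving the map
$g:C\to K$ to its cone. Smooth charts are cut out by the $ce$ equations
$$g_1d_C=d_Kg_0,$$
where $C^0,C^1,K^0,K^1$ now have ranks $c,c+r,e,e$. Where $d_C$ is injective,
these are independent linear conditions on $g_1$, and $d_K$ is unconstrained.
Suppose instead that $d_C$ has kernel of dimension $t>0$, on which $g_0$ has
rank $\rho$. Such solutions have codimension
$$t(t+r)+(c-t)e+\big(te-\rho(t-\rho)\big)>ce.$$
The chart is thus a classical complete intersection in which the locus
$\det d_K\neq0$ is dense. On that locus $f$ is an isomorphism, and the formula
is the functoriality of $\tau$. By (i), the two sides are sections of a line
bundle, so they agree everywhere.

For (iii), we first work over $Q$. The scheme $\mathbb P(A)$ fibers over
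$\mathbb P(A^0)$, with fiber the scheme of complexes in which $a$ is lowered by
one. Hence $\mathbb P(A)$ is Gorenstein of dimension $\dim Q-r-1$, and $H^2(A)$
vanishes on it away from codimension two. Where $h^0\leq1$, the adjoint of
$\gamma_A$ is a map of line bundles on $\mathbb P(A)$, so we may check it where
$H^2(A)=0$. There, locally, $A=[\cO\to\cO^{r+1}]$ and $\Sym^rA^\vee$ is the
Koszul resolution of $\cO_{\mathbb P(A)}$ with its last term removed. By (i),
$\gamma_A$ is a unit times the Koszul class, as required.

Finally, the hypotheses in (iii) make the classifying map from $S$ to the stack
of complexes quasi-smooth. It then has finite Tor-amplitude, so pullback along
it commutes with $\pi^!$ on line bundles. \qed

\begin{lemma}\label{l3}
Let $A,B,C$ have rank $-r$, with $A,B$ of amplitude $[0,2]$ and $C$ of
amplitude $[0,1]$. Let $\mu:A\otimes B\to C$ be a morphism such that, at every
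geometric point, $\mu(a,b)\neq0$ for all nonzero $a\in H^0(A)$ and
$b\in H^0(B)$. Set
$$\theta_A=\theta(B(-1)\to C)\ \text{ on }\mathbb P(A),\qquad
\theta_B=\theta(A(-1)\to C)\ \text{ on }\mathbb P(B).$$
Then
$$\gamma_A(\theta_A)=\pm\gamma_B(\theta_B)\quad\text{in}\quad
H^{r+1}(S,\ \det A\otimes\det B\otimes\det C^{-1}).$$
\end{lemma}

\proof Under $\mu:\Tot A\times_S\Tot B\to\Tot C$, the preimage of the zero
section is set-theoretically $\{a=0\}\cup\{b=0\}$. Let $\cH$ be the part of
bidegree $(r,r)$ of the local cohomology along this union. Pullback gives a
morphism $\mu^\star:\cH(C)\to\cH$. Removing $\{a=b=0\}$ separates the two
pieces of the union, so there is a triangle
$$\cH\to\big(\pi_\star\cO_{\mathbb P(A)}(r)\otimes\cH(B)\big)\oplus
\big(\cH(A)\otimes\pi_\star\cO_{\mathbb P(B)}(r)\big)
\to\cH(A)\otimes\cH(B)[1].$$
Up to sign, the second arrow consists of the two boundary maps from
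\eqref{tri}. Precomposed with $\mu^\star$, the components of the first arrow are
the pullbacks along $B(-1)\to C$ and $A(-1)\to C$. The composite of the two
arrows is zero. We apply $\tau_A\otimes\tau_B$ and use parts (i) and (ii) of
Lemma \ref{l2}. \qed

\stepcounter{section}
\subsection{Strange duality and vanishing}
For $F\in\mw$, write $\theta_F\in H^0(\mv,\tw)$ for the restriction of $\theta$.
It is well defined up to a scalar.

\begin{theorem}\label{main}
Let $v,w$ satisfy \eqref{vw}, with $v$ primitive. Let $\sigma$ be adapted to
$(v,w)$ and generic for both vectors. Then
\begin{enumerate}
\item[(i)] $H^\star(\mv,\cO)=k[\eta]/(\eta^{n+1})$, with $\eta$ of degree $2$;
\item[(ii)] $H^j(\mv,\tw)=0$ for $j>0$, while $H^0(\mv,\tw)$ has dimension
$\binom{n+m}{n}$ and is spanned by the sections $\theta_F$;
\item[(iii)] $\mathsf D$ is injective, and it is an isomorphism if $w$ is
primitive.
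\end{enumerate}
\end{theorem}

\proof Set $M=\mv$ and $r=v^2=2n-2$. The universal object lives on a
$\mathbb G_m$-gerbe over $M$. We pass to such gerbes without change of notation.
Sheaves of weight zero descend and have the same cohomology.

\vskip.1in
\noindent{\it Traces.} Let $E_0$ be the universal object over $M$, and let $G$
be a family of objects of $\mathcal D$ over a base $S$. Endomorphisms of $G$
act on $\RHom(E_0,G)$. By functoriality of Hochschild homology, the trace of
this action factors as
\begin{equation}\label{hh}
\RHom(G,G)\to HH_\star(\mathcal D)\otimes\cO_S\to\RG(M,\cO)\otimes\cO_S.
\end{equation}
The second arrow is defined over $k$ and does not depend on $G$. On $\Ext^2$,
the first arrow is the Serre trace to $HH_{-2}=k$, which is onto for $G\neq0$.
Let $\eta\in H^2(M,\cO)$ be the image of $1\in HH_{-2}$. The derivative of the
determinant is the trace \cite{STV}, so \eqref{hh} computes the variation of
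the line bundle $\delta(E_0,G)$ on $M$ as $G$ moves.

Let $k[\epsilon]=k\oplus k[1]$. Deformations of $G$ over $k[\epsilon]$
correspond to elements of $\Ext^2(G,G)$. We write $G_\epsilon$ for one of trace
$1$. For $F\in\mw$, the bundle $\delta(E_0,F_\epsilon)^{-1}$ is the deformation
of $\tw$ with class $\pm\eta$. The section $\theta_F$ extends to it, as the
determinant of $\RHom(E_0,F_\epsilon)$. The obstruction to extending
$\theta_F$ therefore vanishes:
\begin{equation}\label{kill}
\eta\cdot\theta_F=0\quad\text{in }H^2(M,\tw).
\end{equation}

Let $\cM$ be the derived moduli space with truncation $M$. Since $M$ is smooth
of dimension $\text{ext}^1(E,E)$ and $\Ext^2(E,E)=k$, locally
$\cM=M\times\Spec k[\epsilon]$. The Serre trace trivializes the sheaf
$H^{-1}(\cO_\cM)$. This gives a smooth morphism
$$\epsilon:\cM\to\Spec k[\epsilon]$$
with fiber $M$, whose derivative on $\Ext^2(E,E)$ is the trace. The dualizing
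complex of $\cM$ is thus $\Omega[r+1]$, for a line bundle $\Omega$ which is
trivial on $M$. Any line bundle $\mathcal G$ on $\cM$ sits in a triangle
$\mathcal G|_M[1]\to\mathcal G\to\mathcal G|_M$. We denote its boundary map by
$$\partial_{\mathcal G}:H^j(M,\mathcal G|_M)\to H^{j+2}(M,\mathcal G|_M).$$

\vskip.1in
\noindent{\it The reproducing formula.} Fix a point $E_1\in M$. We make two
choices of an object $V$, a line bundle $L$ on $M$, and an open set $M^\circ$:
\begin{itemize}
\item[(a)] $V$ is semistable of class $v+w$ and phase $\frac14$, with $L=\tw$
and $M^\circ=M$;
\item[(b)] $V=E_1$, with $L=\cO$ and $M^\circ=M\setminus\{E_1\}$.
\end{itemize}
Let $\mathbb V=\epsilon^\star V_\epsilon$, a family over $\cM$. On $M\times\cM$,
with universal objects $E_0$ and $E$, set
$$A=\RHom(E_0,E),\qquad B=\RHom(E,\mathbb V),\qquad C=\RHom(E_0,\mathbb V),$$
and $\Lambda=\det A\otimes\det B\otimes\det C^{-1}$. We claim that
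\begin{equation}\label{split}
\Lambda\cong L\boxtimes\Lambda',\qquad
\text{where }\Lambda'=\Lambda|_{\{E_1\}\times\cM}.
\end{equation}

By (C) and the seesaw lemma, the ratio of the two sides is trivial on
$M\times M$. It is therefore given by a class $\zeta\in H^2(M\times M,\cO)$.
The K\"unneth component $\zeta_{0,2}$ vanishes by the definition of $\Lambda'$.
View the ratio as a family of line bundles on $M$ parametrized by $\cM$. Its
Kodaira-Spencer map is
$$T_\cM|_M\stackrel{d\epsilon}\longrightarrow\cO_M[-1]
\stackrel{\zeta}\longrightarrow\RG(M,\cO)\otimes\cO_M[1].$$
The cone of $d\epsilon$ is $T_M[1]$, which has no nonzero maps to $\cO_M$ or to
$\cO_M[-1]$. So for $i=1,2$, the class $\zeta_{i,2-i}$ vanishes as soon as the
$H^i(M,\cO)$ component of the Kodaira-Spencer map does. That component is the
difference of the traces \eqref{hh} for $E$ and for $\mathbb V$. For $i=1$ it is
zero because $HH_{-1}=0$. For $i=2$ it is determined by its value on
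$\Ext^2(E,E)$, and in this direction $E$ and $\mathbb V$ move with the same
trace by construction. This proves \eqref{split}.

Over $M^\circ\times\cM$, composition $A\otimes B\to C$ satisfies the hypotheses
of Lemma \ref{l3}. Indeed, all three ranks are $-r$, the amplitudes follow from
the phases and Serre duality, and a nonzero map $E_0\to E$ is an isomorphism.
The last fact also shows that $\mathbb P(A)$ is the graph of
$M^\circ\hookrightarrow\cM$ and that $\theta_A$ vanishes nowhere. Lemma
\ref{l2} (iii) applies to $A$, since a generator of $\Ext^2(E,E)$ carries the
identity of $E$ to a generator of $H^2(A)$. On the other side,
$$\mathbb P(B)=M^\circ\times\Gamma,$$
where $\Gamma\to\cM$ is the derived space of nonzero maps $E\to\mathbb V$ up to
scale.

Put $\cL=\Omega\otimes\Lambda'^{-1}$, so that $\cL|_M\cong L$. Let
$\tilde s\in H^j(\cM,\cL)$ have restriction $s\in H^j(M,L)$. We multiply the
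identity of Lemma \ref{l3} by $\tilde s$ and apply the Grothendieck trace
$\int_\cM$ along the second factor. The graph is a section of the projection to
$M^\circ$. By Lemma \ref{l2} (iii), its contribution is $s$, up to a unit
independent of $\tilde s$. Absorbing this constant into the trace, we find
\begin{equation}\label{repro}
s=\int_\cM\gamma_B\big(\tilde s|_\Gamma\cdot\theta_B\big)
\quad\text{in }H^j(M^\circ,L).
\end{equation}

\vskip.1in
\noindent{\it The structure sheaf.} Consider first case (b). Then $\Gamma$ has
a single point, so $\tilde s|_\Gamma=0$ for $j>0$. Restriction from $M$ to
$M^\circ$ is injective on $H^j(\cO)$ for $j<2n$. By \eqref{repro}, the map
$$H^j(\cM,\cL)\to H^j(M,\cO)$$
vanishes for $0<j<2n$. Its Serre dual is the map
$H^{2n-j}(M,\cO)\to H^{2n-j-1}(\cM,\Lambda')$ induced by
$\cO_M[1]\to\Lambda'$. Consequently
$$\partial_{\Lambda'}:H^{i-2}(M,\cO)\to H^i(M,\cO)
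\quad\text{is onto for }0<i<2n.$$

Serre duality in $\mathcal D$ gives
$\Lambda'\cong\delta(E,\mathbb V)\otimes\delta(E,E_1)^{-1}$. Hence
$\partial_{\Lambda'}=\partial_\cO\pm\eta$. The trace which defines $\eta$ can
be taken over $\cM$ as well, so all powers of $\eta$ lift to $\cM$ and are
killed by $\partial_\cO$. By induction, the odd cohomology of $\cO_M$ vanishes
and $\eta^i$ spans $H^{2i}(M,\cO)$ for $i<n$. Since $\chi(\cO_M)=n+1$, none of
these powers is zero. Serre duality on $M$ then gives $\eta^n\neq0$. This
proves (i).

\vskip.1in
\noindent{\it The theta bundle.} We pass to case (a). Over $\Gamma$ we have the
cone $F$ of $E(-1)\to\mathbb V$. It has class $w$, and $\theta_B$ is the
determinant of $\RHom(E_0,F)$.

At each point, $F$ is an extension of $E[1]$ by $V$, so its phases lie in
$[\frac14,1]$. A subobject of phase $1$ has no maps to $V$, so it would map
isomorphically onto the stable object $E[1]$. The extension would split,
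contradicting the fact that $E\to V$ is nonzero. Thus $F$ lies in the derived
stack $\cN$ of objects of class $w$ with phases in $[\frac14,1)$. This stack is
quasi-smooth of finite type. On $M\times\cN$ the complex $\RHom(E_0,F)$ has
amplitude $[0,1]$, so $\theta$ is defined there as a section of
$$\Theta=\delta(E_0,F)^{-1}.$$

The bundle $\Theta$ gives a morphism from $\cN$ to the derived Picard scheme of
$M$. By (i), the component containing $\tw$ is a derived affine scheme with
truncation $\Spec k$, and carries a function of degree $-1$ dual to $\eta$. We
obtain a morphism $\cN\to\Spec k[\epsilon]$. By \eqref{hh}, its derivative on
$\Ext^2(F,F)$ is the Serre trace, up to sign. Its fiber $\cN_0$ is therefore
quasi-smooth, of virtual dimension $w^2+1$. By \eqref{split}, $\Theta$ is an
exterior product on $M\times\Gamma$. So $\Gamma\to\cN$ lifts to
$$\Gamma\to\cN_0.$$

By Lemma \ref{l1} (iii), the semistable locus $\cN_0^{ss}$ has the expected
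dimension, and its smooth stable locus is dense. It is thus a classical reduced
stack, namely the usual stack of semistable objects of class $w$. Let $p$
denote projection to $M$. We will show at the end that the unstable locus
carries no cohomology:
\begin{equation}\label{quant}
p_\star(\Theta|_{M\times\cN_0})=p_\star(\Theta|_{M\times\cN_0^{ss}})
=\tw\otimes\RG(\mw,\tv).
\end{equation}

Granting this, we finish the argument. For fixed $\tilde s$, the right side of
\eqref{repro} is obtained by applying to $\theta$ a morphism of complexes on $M$,
$$\tw\otimes H^0(\mw,\tv)\to p_\star(\Theta|_{M\times\cN_0})
\to p_\star(\Theta|_{M\times\Gamma})\to\tw[j].$$
Such a morphism is a linear map
$\mathsf T(\tilde s):H^0(\mw,\tv)\to H^j(M,\cO)$. Write
$\theta=\sum s_a\otimes t_a$ with the $t_a$ linearly independent. Since $\mw$
is reduced, the $s_a$ have the same span as the $\theta_F$. Formula
\eqref{repro} becomes
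\begin{equation}\label{final}
s=\sum_a\mathsf T(\tilde s)(t_a)\cdot s_a.
\end{equation}

Let $j$ be the largest integer with $H^j(M,\tw)\neq0$. Every class $s$ of this
degree lifts to some $\tilde s$, because $\partial_\cL s$ has degree $j+2$. If
$j>0$, the coefficients in \eqref{final} are multiples of $\eta$ by (i). Then
$s=0$ by \eqref{kill}, a contradiction. So $\tw$ has no higher cohomology, and
\eqref{final} shows that the $\theta_F$ span $H^0(M,\tw)$. With (C), this proves
(ii) and the injectivity of $\mathsf D$.

If $w$ is primitive, Lemma \ref{l1} (ii) allows us to apply the same result to
$(w,-v)$. The theta function is unchanged, because
$\RHom(F,E[1])=\RHom(E,F)^\vee[-1]$. Hence the transpose of $\mathsf D$ is
injective as well, and (iii) follows.

\vskip.1in
\noindent{\it The unstable locus.} It remains to prove \eqref{quant}. The
statement is local on $M$, which we replace by an affine chart. We remove the
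finitely many unstable Harder-Narasimhan strata one at a time. Let
$\iota:\cS\to\cX$ be a stratum which is closed in an open substack $\cX$ of
$M\times\cN_0$. As in \cite{HL1}, \cite{HL2}, we give $\cS$ the derived
structure of the stack of filtered objects. There are no maps from higher to
lower phase, so $\iota$ is unramified and is a closed immersion in every
characteristic.

Consider a graded point $F_1\oplus\cdots\oplus F_l$ of $\cS$, with decreasing
phases, and let $\mathbb G_m$ act on $F_i$ with weight $l-i$. The tangent
complex of $\cS$ at this point is the part of $T_\cX$ of nonnegative weight. In
particular $\cS$ is quasi-smooth. The normal complex is
$$\bigoplus_{i<i'}\RHom(F_i,F_{i'})[1].$$
As both stacks are quasi-smooth, $\iota^!\cO$ is a shifted line bundle, with
the weight of the determinant of the normal complex. In an equivariant
Kuranishi chart, this is the self-duality of the two Koszul complexes. Let $x_i$
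be the class of $F_{i+1}\oplus\cdots\oplus F_l$. The weight of $\iota^!\Theta$
equals
$$-\sum_{i=1}^{l-1}\langle w-x_i,x_i\rangle-\sum_{i=1}^{l-1}\langle v,x_i\rangle
=-\sum_{i=1}^{l-1}\langle x_i,\,v+w-x_i\rangle.$$
The phase of $Z(x_i)$ lies in $[\frac14,\frac12)$, and $Z(w-x_i)$ has positive
imaginary part. Thus $Z(x_i)$ is in the open unit square, and the weight is
negative by \eqref{adapted}.

It follows that $\Theta$ has no cohomology with supports in $\cS$. This is a
case of the quantization theorem of \cite{HL2}, which holds in all
characteristics. We recall the reason. Rescaling filtrations gives a map
$[\mathbb A^1/\mathbb G_m]\times\cS\to\cS$ which is the identity over $1$.
Pulling back along it and comparing weights shows that
$$\RHom(G,\iota^!\Theta)=0$$
for every almost perfect $G$ with nonnegative weights at the graded points. Let
$I$ be the fiber of $\cO_\cX\to\iota_\star\cO_\cS$. The cotangent complex of
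$\iota$ has positive weights, so we may take $G=\iota^\star I^{\otimes q}$ for
any $q\geq0$. If $\mathcal K$ is the local cohomology complex of $\Theta$ along
$\cS$, we deduce
$$\RG(\cX,\mathcal K)=\varinjlim_q\RHom(I^{\otimes q},\mathcal K).$$
This colimit is zero for every bounded below complex $\mathcal K$ supported on
$\cS$. Indeed, d\'evissage reduces us to sheaves pushed forward from $\cS$, and
for these the transition maps vanish. This establishes \eqref{quant} and the
theorem. \qed

\begin{remark}
Since $H^1(\mv,\tw)=0$, a section $s$ has a unique lift $\tilde s$. For
primitive $w$, formula \eqref{final} identifies the inverse of $\mathsf D$ with
the pairing
$$(s,t)\mapsto\int_\cM\gamma_B(\tilde s|_\Gamma\cdot t|_\Gamma),$$
where $t$ is extended to $\cN_0$ by \eqref{quant}. Any semistable $V$ may be
used, whatever the dimension of $\Gamma$.
\end{remark}

\stepcounter{section}
\subsection{Gieseker moduli spaces and the Verlinde sheaves}

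\subsubsection{Kawamata-Viehweg vanishing}
For the vanishing statement, the choice of stability condition can be replaced
by positivity of the line bundle.

\begin{theorem}\label{kv}
Let $X$ be a $K3$ surface over any algebraically closed field, and let $v$ be a
primitive Mukai vector of positive rank with $v^2=2n-2>0$. Let $M$ be the
moduli space of Gieseker stable sheaves of class $v$ for a generic polarization
$H$. If $w\in v^\perp$ has square $2m-2>0$ and $\tw$ is nef, then
$$H^j(M,\tw)=0\ \text{ for }j>0,\qquad h^0(M,\tw)=\binom{n+m}{n}.$$
\end{theorem}

\proof We may assume the characteristic is positive. We have $M=\mv$ for a tilt
condition $\sigma$ near the large volume limit. The GIT construction provides
an ample determinant bundle, so $w$ is a limit of classes
$w'\in v^\perp_{\mathbb Q}$ with $\Theta_{w'}$ ample. Choose a rational central
charge $Z'$ close to $Z_0$, with imaginary part proportional to
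$\langle w',\cdot\rangle$ for such a $w'$. We take it to satisfy the numerical
genericity condition for both $v$ and $w$.

Lift $X$ over $R$ as in Section $2$, together with the lattice $N$ generated by
$H$ and by the divisor components of $v$, $w$ and $Z'$. As $\tw$ is nef, $Z'$
has the same orientation as the central charge of $\sigma$. Join the two by a
path in $(\mathbb Z\oplus N\oplus\mathbb Z)_{\mathbb C}$ avoiding the
hyperplanes orthogonal to $(-2)$-classes. This produces a stability condition
$\sigma'$ over $R$, adapted on $X$ by Lemma \ref{l1}. Let $\mathcal Y$ and
$\mathcal Y'$ be the relative moduli spaces of class $v$ for $\sigma$ and
$\sigma'$. Both are smooth and proper over $R$. The class $\Theta_{w'}$ is
relatively ample on $\mathcal Y$. It is relatively nef on $\mathcal Y'$ by the
positivity lemma of \cite{BM1}, whose proof works over any field.

In characteristic zero, Theorems 1.2 and 10.2 of \cite{BM2} identify the moduli
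space for $\sigma'$ with the birational model attached to the Weyl translate of
$\Theta_{w'}$ in the movable cone. Since $\Theta_{w'}$ is ample, the Weyl
element is the identity. After a finite extension of $R$, the generic fibers of
$\mathcal Y$ and $\mathcal Y'$ are thus isomorphic, compatibly with determinant
line bundles.

We now argue in the manner of Matsusaka and Mumford. Both models are smooth
with trivial relative canonical bundle, so the map
$\mathcal Y'\dashrightarrow\mathcal Y$ is an isomorphism in codimension one. By
the negativity lemma, the two nef classes $\Theta_{w'}$ have the same pullback
to the normalized graph. Ampleness on $\mathcal Y$ then makes
$\mathcal Y'\to\mathcal Y$ a morphism. It contracts no divisor and $\mathcal Y$
is regular, so it is an isomorphism. It identifies the two bundles $\tw$, and
we conclude by Theorem \ref{main}. \qed

\subsubsection{Two examples}
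Suppose $\text{Pic}\,X=\mathbb ZH$, and consider the vectors of \cite{MO3},
\cite{MO4}, with the first one dualized:
$$v=r-H+a\,[\text{pt}],\qquad w=s+H+b\,[\text{pt}],\qquad r,s\geq1.$$
Assume \eqref{vw} and $-a-b>r+s$. Take $\sigma_{\omega,0}$ with
$\omega^2/2=-(a+b)/(r+s)$. The degree of $H$ is minimal, so no wall for $v$ or
$w$ is crossed as $\omega$ grows. Hence $\mw$ consists of stable sheaves, and
$\mv$ of derived duals of stable sheaves.

A class $x$ as in \eqref{adapted} has $c_1(x)=0$. On such classes $Z$ is
proportional to $\langle v+w,\cdot\rangle$. Thus $x=t(v+w)+y$ with $0<t<1$,
$y\perp v+w$ and $y^2\leq0$, and \eqref{adapted} holds. Theorem \ref{main}
gives the duality for these Gieseker moduli spaces in all characteristics.

For a very general cubic fourfold, the Mukai lattice is $A_2$ and
\eqref{adapted} is automatic. Orthogonal vectors of squares $2$ and $6$ give
the variety of lines and the Lehn-Lehn-Sorger-van Straten eightfold \cite{LPZ}.
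This pair is discussed as an instance of strange duality in \cite{De}. By
Theorem \ref{main}, their $15$-dimensional spaces of theta functions are dual.

\subsubsection{The Verlinde sheaves and further questions}
Consider a family of $K3$ surfaces over a Noetherian base, possibly of mixed
characteristic. Let $v,w$ be primitive, and take a relative stability condition
which is adapted and generic on each geometric fiber. The bundle $\Theta$
splits as $\tw\boxtimes\tv$ \'etale locally on the base. Following \cite{MO4},
form the complexes
$$\mathbf W=\mathbf R{\pi_v}_\star\tw,\qquad
\mathbf V=\mathbf R{\pi_w}_\star\tv.$$
By Theorem \ref{main} and base change, they are vector bundles of rank
$\binom{n+m}{n}$, and
$$\mathsf D:\mathbf W^\vee\to\mathbf V$$
is an isomorphism at every point of the base. When the splitting is global, we
obtain the relation $c_1(\mathbf W)=-c_1(\mathbf V)$ sought in \cite{MO4}. We do
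not construct a single such stability condition over the whole moduli stack of
quasipolarized $K3$s.

The proof integrates over a moduli space all of whose objects are stable, and
it applies only to determinant line bundles. Two questions remain.

\begin{question}
In positive characteristic, is $\mathsf D$ an isomorphism for imprimitive
vectors and adapted stability conditions?
\end{question}

\begin{question}
Does Kodaira vanishing hold for every ample line bundle on every variety of
$K3^{[n]}$ type in characteristic $p<2n$?
\end{question}

\end{document}
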